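\documentclass[12pt]{amsproc}
\usepackage{amsmath,amssymb}

\newcommand{\stmt}[1]{\bigskip\noindent{\bf #1}}
\newcommand{\prf}{\bigskip\noindent{\bf {\em Proof.}} }

\begin{document}

\title[Quantum Mixing for Lattices of Higher Rank]{Absolutely Continuous Spectrum and Quantum Mixing for Lattices of Higher Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every lattice in a centre-free semisimple Lie group without compact factors has a Cayley graph with purely absolutely continuous spectrum, whose expanding finite approximations are quantum ergodic and quantum mixing. This applies to $SL_3({\mathbb Z})$ and its congruence quotients.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

The adjacency operator of a regular tree has absolutely continuous spectrum \cite{Ke}, and the eigenfunctions of regular expanders which converge locally to the tree are equidistributed on average. The second fact is the quantum ergodicity theorem of Anantharaman and Le Masson \cite{AL}, extended to other tree-like graphs in \cite{AS}. The first explicit expanders, however, came from groups with property (T), such as $SL_3({\mathbb Z})$, and their local limit is a Cayley graph of such a group. One would like to know whether the two facts persist there. Expansion alone does not imply quantum ergodicity \cite{Mc}, and the recursion which computes the resolvent on a tree is no longer available. To our knowledge, neither fact was known for any Cayley graph of a lattice in a simple Lie group of higher rank.

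We prove that every such lattice, and more generally every finitely generated Zariski dense discrete subgroup of a centre-free semisimple group without compact factors, has a generating set for which both facts hold (Theorem~6.1). The spectral measure $\nu$ has an analytic density on one interval. On the finite graphs $V$, for every orthonormal basis of eigenfunctions $\psi_\alpha$, with eigenvalues $y_\alpha$, and every observable $f$ with mean zero and $|f|\le 1$, we obtain
\[
\frac1{|V|}\sum_{y_\alpha\in I,\ y_\beta\in J}|\langle f\psi_\beta,\psi_\alpha\rangle|^2\le C\,\nu(I)\nu(J)+o(1).
\]
Thus the squared matrix elements have average size $O(1/|V|)$ in every pair of spectral windows, which is the best possible order. The generating set is constructed in the proof. We do not treat arbitrary generating sets, nor the elementary matrices in $SL_3({\mathbb Z})$.

The closest earlier work we know is that of Bordenave, Letrouit and Sabri \cite{BLS}, who prove quantum mixing for Schreier graphs converging to a Cayley graph. They assume absolute continuity of the limiting spectrum, together with strong convergence or with bounds on the resolvent. The higher rank theorems of \cite{BM}, \cite{Pe} concern invariant operators on symmetric spaces and buildings, where spherical analysis is available. For Cayley graphs of quasirandom groups, \cite{MTZ} shows that some eigenbasis is equidistributed. Generators of a free subgroup of the lattice lead back to the tree and to \cite{AL}.

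Our method is to bound the free cumulants of the adjacency operator by the number of self-avoiding polygons in the graph. The passage from small cumulants to an analytic density is the superconvergence argument of Bercovici and Voiculescu \cite{BV}. The two-point formula which controls matrix elements is an operator-valued relative of Voiculescu's partial bi-free $R$-transform \cite{V}. The cancellation among cumulants is in the spirit of the lace expansion \cite{BS}. The generators are built from proximal elements as in \cite{Ti}, and the idea of reaching tree-like behaviour by changing the generators appears, for percolation, in \cite{PS}, \cite{NP}.

Section~1 recalls the combinatorics of cumulants, and Section~2 contains the bound by polygons. The spectral measure is studied in Section~3 and the finite graphs in Section~4. Up to that point the group is arbitrary.

In Section~5 we construct generating sets with few polygons in discrete linear groups. The main theorem and examples are in Section~6.

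\section{Preliminaries on Cumulants of Words}

\noindent
{\bf 1.1.} Let $\Gamma$ be a group and $S\subset\Gamma\setminus\{e\}$ a finite symmetric set, with $D=|S|$. Let $\lambda$ be the left regular representation and $\tau=\langle\,\cdot\,\delta_e,\delta_e\rangle$. We put
\[
A=D^{-1/2}\sum_{s\in S}\lambda(s),\qquad W(z)=\tau((z-A)^{-1}),
\]
and denote by $\nu$ the distribution of $A$ with respect to $\tau$. A word $\omega=(s_1,\dots,s_m)\in S^m$ is {\em closed} if $s_1\cdots s_m=e$.

\stmt{1.2.} We use the standard facts on non-crossing partitions and free cumulants in \cite[Lectures 9--12 and 18]{NS}. Let $\mu$ be the M\"obius function of the lattice $NC(m)$. Both $|NC(m)|$ and the values of $|\mu|$ are at most $4^m$. Given $\omega$, call $P\in NC(m)$ {\em closed} if the subword $\omega_B$ is closed for every block $B$ of $P$. This forces $\omega$ to be closed. The free cumulant of $\lambda(s_1),\dots,\lambda(s_m)$ is
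\[
\kappa(\omega)=\sum_{P\text{ closed}}\mu(P,1_m).
\]
So $|\kappa(\omega)|\le16^m$, and $\kappa$ vanishes on words which are not closed. Also $\kappa(s)=0$ and $\kappa(s,s^{-1})=1$. The moment-cumulant formula reads
\begin{equation}\label{mc}
\tau(\lambda(s_1\cdots s_m))=\sum_{P\in NC(m)}\prod_{B\in P}\kappa(\omega_B).
\end{equation}
The cumulants of $A$ are the real numbers $\kappa_m=D^{-m/2}\sum_{\omega\in S^m}\kappa(\omega)$. If
\[
K(w)=w^{-1}+w+\sum_{m\ge3}\kappa_mw^{m-1},
\]
then $K(W(z))=z$ for large $|z|$.

\stmt{1.3.} Let $\omega$ be closed and put $v_i=s_1\cdots s_i$, $i\in{\mathbb Z}/m$. Arrange the letters around a circle, with a point $\bar i$ between the letters $i$ and $i+1$. The Kreweras complement $P^c$ is a non-crossing partition of these points. The map $P\mapsto P^c$ is an order-reversing bijection and $\mu(P,1_m)=\mu(0_m,P^c)$. The cyclically consecutive points in the blocks of $P^c$ are the pairs $\overline{j-1},\bar i$, where $j$ follows $i$ cyclically in a block of $P$.

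{\em The partition $P$ is closed iff $v$ is constant on each block of $P^c$.} Indeed, if $P$ is closed, the letters strictly between such $i$ and $j$ form a union of closed blocks, whence $v_i=v_{j-1}$. Conversely, if these equalities hold, the product of the $s_i=v_{i-1}^{-1}v_i$ over a block telescopes to $e$.

A {\em chord} of $\omega$ is a pair of distinct points $\bar i,\bar j$ with $v_i=v_j$. Two chords {\em cross} if their four endpoints are distinct and alternate on the circle.

\stmt{1.4. Lemma.} {\em If $\omega$ is closed, then $\kappa(\omega)=\sum_E(-1)^{|E|}$, where $E$ runs through the sets of pairwise non-crossing chords of $\omega$.}

\prf Let $c_k$ be the sum of $(-1)^{\#\text{edges}}$ over the connected non-crossing graphs on $k$ points of a circle. A non-crossing graph amounts to a non-crossing partition together with a connected non-crossing graph on each block. For $k\ge2$ the signed count of all non-crossing graphs is $0$, since the edge $\{1,2\}$ crosses nothing. Hence $\sum_{Q\in NC(k)}\prod_{B\in Q}c_{|B|}=0$ for $k\ge2$, while $c_1=1$. The same recursion determines $\mu(0_k,1_k)$, so that $\prod_{B\in Q}c_{|B|}=\mu(0_m,Q)$ for $Q\in NC(m)$.

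Grouping the sets $E$ by their connected components, we get the sum of $\mu(0_m,Q)$ over those $Q$ on whose blocks $v$ is constant. By 1.3 this is $\kappa(\omega)$.\qed

\section{Cumulants and Polygons}

\noindent
{\bf 2.1. Definition.} A {\em polygon} of length $k\ge3$ is a closed word in $S^k$ for which $v_0,\dots,v_{k-1}$ are distinct. If $0<\delta<1$, we say that $S$ is {\em $\delta$-sparse} if $D\ge\delta^{-2}$ and, for each $k\ge3$, there are at most $(\delta\sqrt D)^k$ polygons of length $k$.

\bigskip
Each block of a minimal closed partition carries either a word $(s,s^{-1})$ or a polygon, since otherwise a closed interval of the block could be split off. We call the blocks of the two kinds {\em pairs} and {\em long blocks}.

\stmt{2.2. Lemma.} {\em If $m\ge3$, $\omega\in S^m$ and $\kappa(\omega)\ne0$, then $\omega$ has two minimal closed partitions $P_0,P$, not necessarily distinct, with no pair in common.}

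\prf Choose any minimal closed partition $P_0$. Let $E_0$ be the set of chords joining cyclically consecutive points of the blocks of $P_0^c$, and order it arbitrarily. Its chords do not cross each other.

Suppose that $E$ is as in Lemma~1.4 and that some chord of $E_0$ is crossed by no chord of $E$. Add the first such chord to $E$, or remove it if it is already there. This does not change which chords of $E_0$ are crossed, so it is a sign-reversing involution. Since $\kappa(\omega)\ne0$, there must be an $E$ which crosses every chord of $E_0$.

By 1.3 the components of $E$ form the complement of a closed partition. Let $P$ be a minimal closed refinement of that partition. Then each chord of $E$ lies within a block of $P^c$.

Assume $\{i,j\}$ is a pair of both $P_0$ and $P$. As $m\ge3$, one of the two arcs between $i$ and $j$ contains a letter, say the arc from $i$ to $j$. Then $\bar i$ and $\overline{j-1}$ are distinct, and they are consecutive both in a block of $P_0^c$ and in a block of $P^c$. The chord joining them belongs to $E_0$, but no chord lying within a block of $P^c$ can cross it. This contradicts the choice of $E$.\qed

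\stmt{2.3. Proposition.} {\em If $S$ is $\delta$-sparse and $m\ge3$, then
\[
D^{-m/2}\sum_{\omega\in S^m}|\kappa(\omega)|\le(256\,\delta^{1/3})^m.
\]
}

\prf Fix $P_0,P\in NC(m)$ with no pair in common. Let $\ell_0,\ell$ be the numbers of letters in their long blocks, and let $Z$ be the number of words for which both partitions are minimal closed. Choosing the letters block by block along $P$ gives
\[
Z\le\delta^{\ell}D^{m/2}.
\]

For a second bound, form a multigraph whose vertices are the pairs of $P_0$ and whose edges are the pairs of $P$ disjoint from the long blocks of $P_0$. It has at least $(m-\ell)/2-\ell_0$ edges, no loops, and degrees at most $2$. Hence a component with $j$ vertices has at most $2(j-1)$ edges. All the letters in a component are determined by one of them. So the component has at most $D\le\delta^{2(j-1)}D^j$ labellings. Multiplying over the components and over the long blocks of $P_0$, we find
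\[
Z\le\delta^{(m-\ell)/2-\ell_0}\,\delta^{\ell_0}D^{m/2}=\delta^{(m-\ell)/2}D^{m/2}.
\]
One of $\ell$ and $(m-\ell)/2$ is at least $m/3$, so $Z\le\delta^{m/3}D^{m/2}$. There are at most $16^m$ choices of $(P_0,P)$, and $|\kappa(\omega)|\le16^m$. Lemma~2.2 completes the proof.\qed

\section{The Spectral Measure}

\noindent
{\bf 3.1.} Let $S$ be $\delta$-sparse with $\delta$ small. By Proposition~2.3, $K$ is holomorphic for $0<|w|<3$. Write $w=re^{i\vartheta}$ and $c=\cos\vartheta$. In terms of the Chebyshev polynomials $T_m,U_m$ we have
\[
\begin{aligned}
\operatorname{Im}K(w)&=\sin\vartheta\Big(r-r^{-1}+\sum_{m\ge3}\kappa_mr^{m-1}U_{m-2}(c)\Big),\\
\operatorname{Re}K(w)&=(r+r^{-1})c+\sum_{m\ge3}\kappa_mr^{m-1}T_{m-1}(c).
\end{aligned}
\]
The two series converge on a fixed complex neighbourhood of $[1/2,2]\times[-1,1]$, where they tend uniformly to $0$ with $\delta$. By the implicit function theorem, the expression in parentheses has a unique zero $r(c)\in[1/2,2]$. It is analytic on $[-1,1]$ and tends to $1$ in $C^1$ as $\delta\to0$.

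On the closed curve ${\mathcal C}$ given by $w(\vartheta)=r(\cos\vartheta)e^{i\vartheta}$, the function $K$ takes real values $y(c)$. The function $y$ is analytic and tends to $2c$ in $C^1$. For small $\delta$ it is therefore an analytic diffeomorphism of $[-1,1]$ onto an interval $[\rho_-,\rho_+]$. All thresholds for $\delta$ here are absolute constants.

\stmt{3.2. Theorem.} {\em There is an absolute constant $\delta_0>0$ such that, if $S$ is $\delta_0$-sparse, then $A$ has spectrum $[\rho_-,\rho_+]$, this spectrum is purely absolutely continuous, and
\[
d\nu(y)=u(y)\sqrt{(\rho_+-y)(y-\rho_-)}\,dy
\]
with $u$ positive and real analytic on $[\rho_-,\rho_+]$.}

\prf In $\tau(A^p)=(2\pi i)^{-1}\oint z^pW(z)\,dz$ substitute $z=K(w)$. The large circle becomes a small negatively oriented loop around $0$, which we deform to ${\mathcal C}$. Combining the contributions of $\vartheta$ and $-\vartheta$ gives
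\[
\tau(A^p)=-\frac1{2\pi i}\oint_{\mathcal C}K(w)^p\,wK'(w)\,dw
=\frac1\pi\int_{\rho_-}^{\rho_+}y^p\operatorname{Im}w\,dy,
\]
where in the last integral $w$ is the point of the upper half of ${\mathcal C}$ with $K(w)=y$. Thus
\begin{equation}\label{dens}
d\nu(y)=\pi^{-1}\operatorname{Im}w\,dy=\pi^{-1}r(c)\sqrt{1-c^2}\,dy,\qquad y=y(c),
\end{equation}
which has the stated form. A spectral projection of $A$ commutes with right translations, so it vanishes as soon as it annihilates $\delta_e$. Hence $\nu$ determines the spectrum and its type.\qed

\section{The Two-point Function and Quantum Mixing}

\noindent
{\bf 4.1.} Let $\pi$ be a unitary representation of $\Gamma$. For a finite set $T\subset\Gamma$ write $\pi(T)=|T|^{-1}\sum_{t\in T}\pi(t)$. We define the operators
\[
\begin{aligned}
M_{p,q}&=D^{-(p+q)/2}\sum_{s_1\cdots s_{p+q}=e}\pi(s_1\cdots s_p),&&p,q\ge0,\\
C_{a,b}&=D^{-(a+b)/2}\sum_{\omega\in S^{a+b}}\kappa(\omega)\,\pi(s_1\cdots s_a),&&a,b\ge1.
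\end{aligned}
\]
In particular $C_{1,1}=\pi(S)$. For small $w,w'$ put
\[
F(w,w')=ww'\Big(1-\sum_{a,b\ge1}C_{a,b}\,w^aw'^b\Big)^{-1}.
\]

\stmt{4.2. Lemma.} {\em For large $|z|$ and $|z'|$ we have
\[
\sum_{p,q\ge0}M_{p,q}\,z^{-p-1}z'^{-q-1}=F(W(z),W(z')).
\]
}

\prf Expand the condition $s_1\cdots s_{p+q}=e$ by \eqref{mc}. Call the first $p$ letters left and the others right, and call a block {\em mixed} if it has letters of both kinds. The mixed blocks $B_1,\dots,B_k$ are nested. If $B_1$ is the outermost, their left parts occur in the order $B_1,\dots,B_k$. Suppose that these blocks have $a$ left and $b$ right letters in all. These letters leave $a+1$ gaps on the left and $b+1$ gaps on the right. Every other block lies in a single gap, and the gaps carry arbitrary non-crossing partitions.

In a nonzero term all blocks are closed, so the letters in each gap have product $e$. Consequently $s_1\cdots s_p$ is the ordered product of the left parts of $B_1,\dots,B_k$. By \eqref{mc}, summing over the contents of a left gap gives $\sum_j\tau(A^j)z^{-j}=zW(z)$. The left gaps, the $a$ letters and the extra factor $z^{-1}$ thus contribute $W(z)^{a+1}$. Likewise the right side contributes $W(z')^{b+1}$. Summing over the mixed blocks gives
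\[
W(z)W(z')\sum_{k\ge0}\Big(\sum_{a,b\ge1}C_{a,b}W(z)^aW(z')^b\Big)^k.
\]
All series converge absolutely for large $|z|,|z'|$.\qed

\stmt{4.3. Proposition.} {\em For $0<\epsilon<1$ there are $\delta(\epsilon)\le\delta_0$ and $C(\epsilon)$ with the following property. If $S$ is $\delta(\epsilon)$-sparse and $\|\pi(S)\|\le1-\epsilon$, then for every vector $f$ there is a function $\chi$ with $|\chi|\le C(\epsilon)\|f\|^2$ and
\[
\langle M_{p,q}f,f\rangle=\iint y^py'^q\,\chi(y,y')\,d\nu(y)\,d\nu(y'),\qquad p,q\ge0.
\]
}

\prf Choose $\delta$ so small that ${\mathcal C}$ lies in the disc $|w|\le1+\epsilon/8$ and that $\sum_{m\ge3}(m-1)2^{m-2}(256\,\delta^{1/3})^m\le\epsilon/8$. For $|w|,|w'|\le1+\epsilon/4$, Proposition~2.3 gives
\[
\Big\|\sum_{a,b\ge1}C_{a,b}w^aw'^b\Big\|\le(1+\epsilon/4)^2(1-7\epsilon/8)\le1-\epsilon/4.
\]
So $F$ is holomorphic on this bidisc, with a bound depending only on $\epsilon$. By Cauchy's estimates, $\|\partial_w\partial_{w'}F\|\le C(\epsilon)$ for $|w|,|w'|\le1+\epsilon/8$.

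We use Lemma~4.2 and change variables as in Theorem~3.2, now in both $z$ and $z'$. This yields
\[
M_{p,q}=-\frac1{4\pi^2}\iint y^py'^q\big(F(w,w')-F(\bar w,w')-F(w,\bar w')+F(\bar w,\bar w')\big)\,dy\,dy',
\]
where $w,w'$ are the points of the upper half of ${\mathcal C}$ over $y,y'$. The expression in parentheses is the integral of $\partial_w\partial_{w'}F$ over the product of two vertical segments. Its norm is at most $4C(\epsilon)\operatorname{Im}w\operatorname{Im}w'$. It remains to compare with \eqref{dens}.\qed

\stmt{4.4. Definition.} A sequence of finite $\Gamma$-sets $V_j$ {\em approximates} $\Gamma$ if, for every $g\ne e$, the proportion of points of $V_j$ fixed by $g$ tends to $0$. This is Benjamini--Schramm convergence of the labelled Schreier graphs to the Cayley graph. We denote by $\pi_j$ the permutation representation on $\ell^2(V_j)$, by $\pi_j^0$ its restriction to functions of mean zero, and we put $A_j=D^{-1/2}\sum_{s\in S}\pi_j(s)$.

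\stmt{4.5. Theorem.} {\em Let $S$ be $\delta(\epsilon)$-sparse, let $(V_j)$ approximate $\Gamma$, and assume $\|\pi_j^0(S)\|\le1-\epsilon$ for all $j$. For each $j$ let $(\psi_\alpha)$ be an orthonormal basis of eigenfunctions of $A_j$, with eigenvalues $y_\alpha$, and let $f_j:V_j\to{\mathbb C}$ have mean zero and satisfy $|f_j|\le1$. Then for all compact intervals $I,J$,
\begin{equation}\label{mix}
\limsup_{j\to\infty}\frac1{|V_j|}\sum_{y_\alpha\in I,\ y_\beta\in J}|\langle f_j\psi_\beta,\psi_\alpha\rangle|^2\le C(\epsilon)\,\nu(I)\nu(J).
\end{equation}
In particular,
\begin{equation}\label{qe}
\lim_{j\to\infty}\frac1{|V_j|}\sum_\alpha\Big|\sum_{v\in V_j}f_j(v)|\psi_\alpha(v)|^2\Big|^2=0.
\end{equation}
}

\prf Let $m_j$ be the measure on $[-\sqrt D,\sqrt D]^2$ which places the mass $|V_j|^{-1}|\langle f_j\psi_\beta,\psi_\alpha\rangle|^2$ at $(y_\alpha,y_\beta)$. Its total mass is at most $1$, and its moments are $|V_j|^{-1}\operatorname{Tr}(\bar f_jA_j^pf_jA_j^q)$, with $f_j$ acting by multiplication. For $g,h\in\Gamma$,
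\[
\operatorname{Tr}(\bar f_j\pi_j(g)f_j\pi_j(h))=\sum_{v:\ ghv=v}\overline{f_j(v)}\,f_j(g^{-1}v).
\]
This is $o(|V_j|)$ if $gh\ne e$, and it equals $\langle\pi_j^0(g)f_j,f_j\rangle$ if $gh=e$. So the $(p,q)$ moment of $m_j$ is $|V_j|^{-1}\langle M_{p,q}f_j,f_j\rangle+o(1)$, where $M_{p,q}$ is formed with $\pi_j^0$.

By Proposition~4.3 there are functions $\chi_j$, with $|\chi_j|\le C(\epsilon)$, such that all moments of $m_j-\chi_j\cdot(\nu\otimes\nu)$ tend to $0$. These measures have bounded variation and a common compact support, so they tend weakly to $0$. Approximating the indicator of $I\times J$ from above by continuous functions gives \eqref{mix}.

Finally, divide $[-\sqrt D,\sqrt D]$ into finitely many intervals $I_k$. By \eqref{mix}, the upper limit in \eqref{qe} is at most $C(\epsilon)\sum_k\nu(I_k)^2$. This is arbitrarily small because $\nu$ has no atoms.\qed

\section{Sparse Generating Sets of Linear Groups}

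\noindent
{\bf 5.1.} In this section $\Gamma\subset SL_d({\mathbb R})$, $d\ge2$, is a finitely generated discrete subgroup, acting on row vectors with the Euclidean norm. We make three assumptions.
\begin{itemize}
\item[(i)] The action is irreducible, and $-I\notin\Gamma$.
\item[(ii)] The Zariski closure ${\mathbf G}$ of $\Gamma$ in $SL_d({\mathbb C})$ is connected.
\item[(iii)] For some $\gamma\in\Gamma$, each of $\gamma$ and $\gamma^{-1}$ has a unique, algebraically simple, eigenvalue of largest modulus, and the two moduli are equal.
\end{itemize}
Replacing $\gamma$ by $\gamma^2$, we obtain $\Lambda>1$, $\theta>0$, nonzero vectors $\xi_\pm$ and nonzero functionals $\varphi_\pm$ such that
\[
v\gamma^{\pm N}=\Lambda^N\big(\varphi_\pm(v)\xi_\pm+O(\Lambda^{-2\theta N})\|v\|\big),\qquad\varphi_+(\xi_-)=0.
\]
Put $c(g)=\varphi_+(\xi_-g)$. By (i), this regular function is not identically zero on ${\mathbf G}$.

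\stmt{5.2. Lemma.} {\em Let $T_0$ be a finite generating set of $\Gamma$ and let $0<\epsilon_0\le2$. There are a finite symmetric generating set $T\not\ni e$ and $0<\epsilon<1$ such that:}

a) {\em $c(g)\ne0$ for all $g\in T\cup(T^2\setminus\{e\})$;}

b) {\em if a unitary representation $\pi$ satisfies $\max_{t\in T_0}\|\pi(t)\zeta-\zeta\|\ge\epsilon_0\|\zeta\|$ for all $\zeta$, then $\|\pi(T)\|\le1-\epsilon$.}

\prf For each $t\in T_0\cup\{e\}$ write $t=u_tu'_tu''_t$, with $u_t,u'_t\in\Gamma$ still to be chosen. Let $T$ consist of all these factors and their inverses.

As the parameters $u_t,u_t'$ range over ${\mathbf G}$, any two different factors range over all of ${\mathbf G}^2$. Moreover, the squares are Zariski dense in ${\mathbf G}$. So each of the finitely many conditions in a) is the non-vanishing of a nonzero regular function on an irreducible variety. By Zariski density they can all be met in $\Gamma$. Since $c(e)=0$, we have $e\notin T$.

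For a unit vector $\zeta$ we have
\[
\sum_{u\in T}\|\pi(u)\zeta\mp\zeta\|^2=2|T|(1\mp\langle\pi(T)\zeta,\zeta\rangle).
\]
Under the hypothesis of b), some $u\in T$ has $\|\pi(u)\zeta-\zeta\|\ge\epsilon_0/3$. Since $u_eu_e'u_e''=e$, some $u\in T$ has $\|\pi(u)\zeta+\zeta\|\ge2/3$. We may thus take $\epsilon=\epsilon_0^2/(18|T|)$.\qed

\stmt{5.3. Lemma.} {\em For every $n\ge d$ there are $h_1,\dots,h_n\in\Gamma$ such that the unit vectors $\xi_i=\xi_+h_i/\|\xi_+h_i\|$ and the functionals $\varphi_i(v)=\varphi_-(vh_i^{-1})$ satisfy:}

a) {\em any $d$ of the $\xi_i$ are linearly independent, and so are any $d$ of the $\varphi_i$;}

b) {\em for every $g\in\Gamma\setminus\{e\}$, at most $3\dim{\mathbf G}$ pairs $(i,j)$ have $\xi_ig\in{\mathbb R}\xi_j$.}

\prf By irreducibility, a) is a nonempty Zariski open condition on ${\mathbf G}^n$. Put $q=\dim{\mathbf G}$, and let $g\in{\mathbf G}$ be non-scalar. The condition $\xi_+h_ig\in{\mathbb C}\xi_+h_j$, which we call a {\em coincidence}, is a proper closed condition on the variables $h_i,h_j$. For $i\ne j$ this holds because the orbit $\xi_+{\mathbf G}$ spans ${\mathbb C}^d$. For $i=j$, if it held identically, the irreducible variety $\xi_+{\mathbf G}$ would lie in one eigenspace of $g$, and $g$ would be scalar.

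Fix $q+1$ pairs $(i,j)$ with pairwise disjoint sets of indices. For each non-scalar $g$, the corresponding coincidences define a subset of ${\mathbf G}^n$ of codimension at least $q+1$. The union of these subsets over all such $g$ is constructible, of codimension at least $1$. There are finitely many choices of the pairs. So we can choose $(h_i)\in\Gamma^n$ satisfying a) and lying outside all these unions.

Now let $g\in\Gamma\setminus\{e\}$, which is non-scalar by (i). The lines ${\mathbb R}\xi_i$ are distinct, so the coincidences of $g$ form a partial injection. Each of them therefore shares an index with at most two others. A maximal disjoint family has at most $q$ members, and b) follows.\qed

\stmt{5.4.} With $T$ and the $h_i$ fixed, we put
\[
S=\bigcup_{i=1}^nh_i^{-1}\gamma^{-N}\,T\,\gamma^Nh_i,\qquad L=2N\log\Lambda.
\]
In what follows $N\to\infty$. The constants in $O$ and $o$ may depend on $T$ and the $h_i$, but on nothing else. For $g\in T\cup(T^2\setminus\{e\})$, Lemma~5.2\,a) gives
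\begin{equation}\label{rk}
v\,h_i^{-1}\gamma^{-N}g\gamma^Nh_i=e^L\big(c_{i,g}\,\varphi_i(v)\,\xi_i+O(e^{-\theta L})\|v\|\big),
\end{equation}
with constants $c_{i,g}\ne0$. For large $N$ the union defining $S$ is therefore disjoint, and $|S|=n|T|$. Each $s\in S$ has an {\em index} $i(s)$, and $i(s^{-1})=i(s)$. The set $S$ is symmetric and generates $\Gamma$.

Put $\eta=\min(\theta/2,1/4)$. A {\em step} is a pair $(v,s)$ with $v\ne0$ and $s\in S$. Its {\em increment} is $\Delta=\log(\|vs\|/\|v\|)$. The step is {\em up} if $\Delta\ge(1-\eta)L$, {\em down} if $\Delta\le-(1-\eta)L$, and {\em intermediate} otherwise. Since $\eta<\theta$, applying \eqref{rk} to $s$ and to $s^{-1}$ shows that
\begin{equation}\label{dir}
\frac{vs}{\|vs\|}=\pm\xi_{i(s)}+o(1)\ \text{ if it is up},\qquad
\frac{v}{\|v\|}=\pm\xi_{i(s)}+o(1)\ \text{ if it is down}.
\end{equation}

By Lemma~5.3\,a) and compactness there is $0<\beta<1$ with the following two properties. For any unit vector $v$, fewer than $d$ indices have $|\varphi_i(v)|<\beta$. For any functional $\varphi$ of norm one, fewer than $d$ indices have $|\varphi(\xi_i)|<\beta$. Put $B=\log(2/\beta)$.

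For $g\in\Gamma\setminus\{e\}$ the singular value decomposition provides a functional $\varphi_g$ of norm one with $\|vg\|\ge\|g\|\,|\varphi_g(v)|$ for all $v$. We set
\[
X(g)=\{i:|\varphi_g(\xi_i)|<\beta\}\cup\{i:\xi_ig\in{\mathbb R}\xi_j\text{ for some }j\}.
\]
Then $|X(g)|\le d_1$, where $d_1=d+3\dim{\mathbf G}$ does not depend on $n$.

\stmt{5.5. Lemma.} {\em For all sufficiently large $N$ the following hold.}

a) {\em Every step has $|\Delta|\le(1+\eta/20)L$. For each $v\ne0$, at most $d|T|$ letters $s$ give $\Delta<(1-\eta/20)L$.}

b) {\em If $(v,s)$ is up and $(vs,s')$ is down, then $ss'=e$.}

c) {\em Let $g\in\Gamma\setminus\{e\}$, let $(v,s)$ be up and let $(vsg,s')$ be down. Put $Y=\log(\|vsg\|/\|vs\|)$. If $Y\le B$ then $i(s)\in X(g)$. If $Y>B$ then $i(s')\in X(g^{-1})$.}

\prf a) By \eqref{rk}, $\|s^{\pm1}\|=O(e^L)$. Also $\Delta\ge L-O(1)$ whenever $|\varphi_{i(s)}(v)|\ge\beta\|v\|$.

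b) By \eqref{dir}, $s$ and $s'$ have the same index $i$. Let $\|v\|=1$. Since the first step is up, $|\varphi_i(v)|\ge e^{-\eta L-O(1)}$. If $ss'\ne e$, then \eqref{rk} applies to $ss'$ and gives $\|vss'\|\ge e^{(1-\eta)L-O(1)}$. Since the second step is down, $\|vss'\|\le e^{\eta L+O(1)}$. These bounds are incompatible.

c) Let $x$ and $x'$ be the unit vectors in the directions of $vs$ and $vsg$. By \eqref{dir}, $x=\pm\xi_{i(s)}+o(1)$ and $x'=\pm\xi_{i(s')}+o(1)$, uniformly in $g$.

If $Y>B$, then $\|x'g^{-1}\|=e^{-Y}$ and $\|g^{-1}\|\ge1$, so $|\varphi_{g^{-1}}(x')|\le\beta/2$. Hence $i(s')\in X(g^{-1})$.

If $Y\le B$ and $\|g\|\ge e^{2B}$, then $|\varphi_g(x)|\le e^Y/\|g\|\le\beta/2$. Hence $i(s)\in X(g)$.

There remain the $g$ with $\|g\|<e^{2B}$. Since $\Gamma$ is discrete, they form a finite set, which does not depend on $N$. For such $g$ the angle between the lines ${\mathbb R}\xi_{i(s)}g$ and ${\mathbb R}\xi_{i(s')}$ is $o(1)$. This angle takes only finitely many values, so it is zero for large $N$. Again $i(s)\in X(g)$.\qed

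\stmt{5.6. Proposition.} {\em There is a constant $C$, depending only on $d$, $\dim{\mathbf G}$ and $|T|$, with the following property. For every $n\ge d$ and all sufficiently large $N$, the number of polygons of any length $k\ge3$ in $S$ is at most
\[
C^k\,n^{(1/2-\eta/40)k}.
\]
Consequently, for every $\delta>0$ we can choose $n$, and then $N$, so that $S$ is $\delta$-sparse.}

\prf Take $N$ so large that Lemma~5.5 holds and $B\le L/2$. Fix a nonzero vector $x_0$. To a polygon $(s_1,\dots,s_k)$ attach the vectors $x_j=x_0s_1\cdots s_j$ and the steps $(x_{j-1},s_j)$. Since $x_k=x_0$, the steps are arranged in a cycle and their increments add up to $0$. Let $b$ be the number of intermediate steps.

\bigskip
{\bf Case 1. $b>k/10$.} Let $a$ be the number of steps with increment at least $(1-\eta/20)L$. Adding the increments and using Lemma~5.5\,a), we get
\[
0\ge a(1-\eta/20)-b(1-\eta)-(k-a-b)(1+\eta/20).
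\]
Hence $2a\le k(1+\eta/20)-b\eta$, and $a\le(1/2-\eta/40)k$.

Choose the positions of these $a$ steps, and then choose the letters from left to right. There are at most $n|T|$ choices at each of these positions. At every other position there are at most $d|T|$ choices, by Lemma~5.5\,a). So this case contributes at most $(2d|T|)^kn^{(1/2-\eta/40)k}$ polygons.

\bigskip
{\bf Case 2. $b\le k/10$.} We now reveal the letters from the inside outwards. First reveal the types of all the steps, and the letters at the intermediate steps. An {\em arc} will mean a maximal cyclic interval of revealed letters. Write $Y(I)$ for the sum of the increments in an arc $I$.

Suppose some arc is immediately preceded by an unrevealed up step and immediately followed by an unrevealed down step. Take the first such arc $I$, in a fixed order. The product $g$ of its letters is known, and $g\ne e$ because the word is a polygon. If $Y(I)\le B$, reveal the preceding letter. If $Y(I)>B$, reveal the following letter. By Lemma~5.5\,c), this move has at most $2d_1|T|$ possible outcomes, counting the choice of side. Repeat as long as possible.

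We claim that at most $3b$ letters remain unrevealed. Consider
\[
\Phi=\sum_I\max(|Y(I)|,2L),
\]
the sum being over the current arcs. Merging adjacent intervals cannot increase $\Phi$. In particular $\Phi\le2Lb$ at the start. A move adds a positive increment to a value $Y\le B$, or a negative increment to a value $Y>B$. In both cases the new value has modulus at most $\max(|Y|,2L)$. Thus $\Phi\le2Lb$ throughout.

When the procedure stops, no unrevealed up step is followed, in the cyclic order of the unrevealed steps, by an unrevealed down step. Indeed, they cannot be separated by an arc, by the stopping rule. They cannot be adjacent, by Lemma~5.5\,b). So all unrevealed steps have the same type. If there are $r$ of them, then $r(1-\eta)L\le\Phi$, since the increments add up to $0$. Hence $r\le3b$, as claimed.

Finally reveal the remaining letters. At most $4b\le2k/5$ letters have been chosen without restriction. So this case contributes at most
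\[
3^k\,(2d_1|T|)^k\,(n|T|)^{2k/5}
\]
polygons. As $2/5\le1/2-\eta/40$, the bound follows. For the last assertion it suffices to take $n$ with $Cn^{-\eta/40}\le\delta$ and $n\ge\delta^{-2}$.\qed

\section{Lattices and Examples}

\noindent
{\bf 6.1. Theorem.} {\em Let $G$ be a nontrivial connected semisimple Lie group with trivial centre and no compact factors. Let $\Gamma\subset G$ be a finitely generated Zariski dense discrete subgroup, for instance a lattice. Fix a finite generating set $T_0$ and $0<\epsilon_0\le2$. Then $\Gamma$ has a finite symmetric generating set $S$ with the following properties.}

a) {\em The adjacency operator of the Cayley graph of $(\Gamma,S)$ has purely absolutely continuous spectrum. The spectrum is one interval, and the density of states has the form given in Theorem~$3.2$.}

b) {\em Let $(V_j)$ be any sequence of finite $\Gamma$-sets which approximates $\Gamma$ and satisfies
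\[
\max_{t\in T_0}\|\pi_j(t)\zeta-\zeta\|\ge\epsilon_0\|\zeta\|
\]
for all $\zeta\in\ell^2(V_j)$ of mean zero. Then the Schreier graphs of $(V_j,S)$ satisfy the mixing bound \eqref{mix}, with a constant depending only on $\epsilon_0$ and $|T_0|$, and the quantum ergodicity statement \eqref{qe}. This holds for every choice of orthonormal eigenbases.}

\prf We first realize $\Gamma$ as in 5.1. Let ${\mathfrak g}={\mathfrak k}\oplus{\mathfrak a}\oplus{\mathfrak n}$ be an Iwasawa decomposition and let $p=\dim{\mathfrak n}$. The line $\bigwedge^p{\mathfrak n}$ is the weight space in $\bigwedge^p{\mathfrak g}$ of the highest restricted weight $\sigma$, the sum of the positive roots with multiplicities. It generates an irreducible subrepresentation. The lowest weight of this subrepresentation is $-\sigma$, again with multiplicity one.

Every simple factor of $G$ acts nontrivially and the centre is trivial, so the representation is faithful and its image does not contain $-I$. The image, being connected and semisimple, is closed in the special linear group. Thus $\Gamma$ remains discrete. Its Zariski closure is that of the image of $G$, which is connected, and $\Gamma$ acts irreducibly.

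Every Zariski dense subgroup of $G$ contains a loxodromic element \cite{BL}, \cite{Pr}. This is a conjugate $\gamma$ of $m\exp H$, where $H$ lies in the open Weyl chamber and $m$ lies in the compact centralizer of ${\mathfrak a}$. Both $\gamma$ and $\gamma^{-1}$ have a simple dominant eigenvalue of modulus $e^{\sigma(H)}$. So (i)--(iii) hold.

Now choose $T$ and $\epsilon$ by Lemma~5.2. We have $|T|=6|T_0\cup\{e\}|$ at most, so $\epsilon$ is bounded below in terms of $\epsilon_0$ and $|T_0|$. Next choose $S$ by Proposition~5.6 to be $\delta(\epsilon)$-sparse. Part a) is Theorem~3.2. For b), observe that $\pi_j^0(S)$ is an average of $n$ unitary conjugates of $\pi_j^0(T)$. Hence $\|\pi_j^0(S)\|\le1-\epsilon$, and Theorem~4.5 applies.

Lattices in $G$ are finitely generated, and they are Zariski dense by Borel's theorem \cite{Ma}.\qed

\stmt{6.2. Corollary.} {\em If $\Gamma$ is a lattice in $G$ and all simple factors of $G$ have real rank at least $2$, then one generating set $S$ satisfies {\rm a)}, and satisfies \eqref{mix} and \eqref{qe} for every sequence of finite transitive $\Gamma$-sets approximating $\Gamma$.}

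\prf The group $\Gamma$ has property (T) \cite{Ma}. Take $\epsilon_0$ to be a Kazhdan constant of $T_0$.\qed

\stmt{6.3.} {\em Congruence quotients.} Let $\Gamma=PSL_d({\mathbb Z})$, $d\ge3$, which is $SL_d({\mathbb Z})$ when $d$ is odd. A fixed $g\ne e$ lies outside the principal congruence subgroup $\Gamma(q)$ for large $q$, and then it acts without fixed points on $\Gamma/\Gamma(q)$. So Corollary~6.2 applies to the Cayley graphs of all the groups $\Gamma/\Gamma(q)$, $q\to\infty$, with one set of integer generators.

It also applies to the Schreier graphs on the projective spaces ${\mathbb P}^{d-1}({\mathbb F}_p)$, $p\to\infty$. Indeed, these actions are transitive, and the fixed points of a non-scalar matrix lie in at most $d$ proper subspaces.

\end{document}
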